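\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\lis}{lis}
\DeclareMathOperator{\row}{row}
\newcommand{\cA}{\mathcal{A}}

\begin{document}
\title{Longest increasing subsequences in all subintervals of a word and the space complexity of range LIS queries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the lengths of the longest increasing subsequences in all subintervals of a word of length $n$ can be stored in $O(n)$ bits, which is optimal, so that any one of them can be retrieved in time $O(\alpha(n))$, where $\alpha$ is the inverse Ackermann function. The best previous bounds were $O(n\log n)$ bits and time $O(\log n/\log\log n)$. In particular, the words of length $n$ produce only exponentially many tables of these lengths. The proof rests on a new inequality for the crossings in the arc diagram that records such a table.
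\end{abstract}

\section{Introduction}\label{sec:intro}

This paper determines how much information is carried by the lengths of the longest increasing subsequences in the subintervals of a word. The question comes from the range LIS problem, which we describe after fixing some notation, and to which we return in Section~\ref{sec:main}.

For a word $u$ over a totally ordered alphabet, let $\lis(u)$ be the greatest length of a strictly increasing subsequence of $u$. The \emph{table} of $w=w_1\cdots w_n$ is the function
$$L(i,j)=\lis(w_i\cdots w_j)\qquad(1\le i\le j\le n),$$
and we write $T_n$ for the number of different tables of words of length $n$. The \emph{range LIS problem} asks for a data structure, built from $w$, that returns $L(i,j)$ when given $i$ and $j$. The word itself is not available to the query algorithm.

We use the standard word RAM, in which arithmetic and bitwise operations on words of $\Theta(\log n)$ bits take constant time. Logarithms have base 2. Let $A_0(s)=s+1$, and let $A_{c+1}(s)$ be the result of applying $A_c$ to $s$ a total of $s+1$ times. The inverse Ackermann function $\alpha(n)$ is the least $c$ with $A_c(1)\ge n$.

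Since the work of Tiskin~\cite{Tiskin2008}, the best known bound on the space needed for range LIS has been of order $n\log n$ bits, while the evident lower bound is linear. We close this gap.

\begin{thm}\label{thm:main}
The table of any word of length $n$ can be stored in $O(n)$ bits so that each entry can be computed in worst-case time $O(\alpha(n))$.
\end{thm}

The space bound cannot be improved, as the following enumerative result shows.

\begin{thm}\label{thm:count}
The limit $\gamma=\lim T_n^{1/n}$ is finite, and $2^{n-1}\le T_n\le\gamma^n\le 2^{104n}$ for all $n\ge1$.
\end{thm}

Thus the space complexity of the problem is $\Theta(n)$ bits, and the query time in Theorem~\ref{thm:main} is within a factor $O(\alpha(n))$ of optimal. We do not know whether the time can be made constant. We have not tried to optimize the constant $104$ or the time needed to build the structure.

We first explain what stands in the way of such bounds. A table is equivalent to a set of fewer than $n$ arcs on $\{1,\ldots,n\}$, and a query amounts to counting the arcs inside an interval. Earlier solutions treat these arcs as an arbitrary partial permutation, for which the previous bounds are optimal. One might hope that the arcs avoid some fixed pattern, but every pattern occurs (Remark~\ref{rmk:patterns}). What we show instead is that complicated patterns need room. Among the arcs that leave an interval $W$ to the right, give each arc a \emph{depth}, the size of the largest family of mutually crossing arcs in which it comes last. Then \emph{the depths add up to at most $|W|$}.

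We prove this inequality in Section~\ref{sec:arcs} (Theorem~\ref{thm:depth}) by following a labeled version of the first row of Schensted's tableau. In Section~\ref{sec:count} we deduce that the arcs remain sparse when positions are merged into blocks, and we prove Theorem~\ref{thm:count}. In Section~\ref{sec:points} we show that points of small total depth can be counted quickly. Section~\ref{sec:main} combines these results to prove Theorem~\ref{thm:main}.

We end the introduction with a short account of earlier work.

Albert, Golynski, Hamel, L\'opez-Ortiz, Rao and Safari~\cite{Albert2004} showed how to maintain the first rows of the insertion tableaux of all suffixes of a word at once. Tiskin~\cite{Tiskin2008,Tiskin2015} described the table by a permutation, which he computed in time $O(n\log^2n)$, and so reduced range LIS to dominance counting. With the structure of J\'aJ\'a, Mortensen and Shi~\cite{JaJa2004}, this gives $O(n\log n)$ bits and query time $O(\log n/\log\log n)$. For general permutations P\u{a}tra\c{s}cu~\cite{Patrascu2007} proved that this time is optimal, even with polylogarithmically more space. One can save a factor of two in the encoding by noting that the Robinson--Schensted recording tableau of a permutation determines its table. This gives $T_n\le (n!)^{1/2+o(1)}$, and we know of no better earlier bound.

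Karthik C.~S. and Rahul~\cite{Karthik2024} studied several variants of range LIS and proposed further study of the problem in the data structure setting. Gawrychowski, Gorbachev and Kociumaka~\cite{GGK2024} showed how to report the subsequence itself, and there are recent results on weighted~\cite{Korogi2026} and two-dimensional~\cite{Gravina2026} queries. These works extend the class of queries. They do not lower the space or the query time for the lengths. For comparison, range minimum queries are known to need only $2n+o(n)$ bits~\cite{FischerHeun2011}.

Our method has a model in pattern avoidance. Marcus and Tardos~\cite{MarcusTardos2004} bounded the density of a pattern-avoiding matrix by merging rows and columns into blocks, and Klazar~\cite{Klazar2000} had shown how such a bound yields an exponential count. Pilipczuk, Soko{\l}owski and Zych-Pawlewicz~\cite{PSZ2022} and Kozma and Opler~\cite{KozmaOpler2025} turned this kind of sparsity into $O(n)$-bit structures, the latter with range counting in time $O(\log\log n)$ for pattern-avoiding permutations. Kozma and Opler ask for compact representations of classes that are not defined by pattern avoidance. The arc diagrams studied here are such a class.

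\section{Arcs and their depths}\label{sec:arcs}

Throughout the paper we may assume that the letters of $w$ are distinct. Indeed, breaking each tie so that the earlier letter becomes the larger does not change which subsequences are strictly increasing. We set $L(i,i-1)=0$.

\subsection{Labeled rows}

To \emph{insert} a letter $x$ into an increasing sequence, replace the least entry larger than $x$ by $x$, or append $x$ if there is no such entry. Let $\row(u)$ be the result of inserting the letters of $u$, from left to right, into the empty sequence.

\begin{fact}[\cite{Schensted1961}]\label{fact:schensted}
The length of $\row(u)$ is $\lis(u)$.
\end{fact}

The construction in this subsection is that of~\cite{Albert2004}, and equation~\eqref{eq:arcs} below is a form of Tiskin's description of the table. We give the proofs because we need the details.

\begin{definition}\label{def:labels}
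Fix a position $a$. For $j\ge a-1$ we define a sequence $\pi^{a,j}$ of distinct \emph{labels}, one for each entry of $\row(w_a\cdots w_j)$. The sequence $\pi^{a,a-1}$ is empty. Suppose that $\pi=\pi^{a,j-1}$ has length $k$.

If $w_j$ is appended to the row, append $j$ to $\pi$. Otherwise $w_j$ replaces the entry in some position $p$. Let $r_1<\cdots<r_m$ be the left-to-right maxima of $\pi_p\cdots\pi_k$, and let $p=q_1<\cdots<q_m$ be their positions in $\pi$. Put $j$ in position $q_1$, move $r_t$ to position $q_{t+1}$ for each $t<m$, and remove $r_m$. We say that $r_m$ is \emph{discarded at time $j$}.
\end{definition}

For example, if $w=563412$ and $a=1$, then we obtain
$$\begin{array}{c|cccccc}
j&1&2&3&4&5&6\\\hline
\row(w_1\cdots w_j)&5&56&36&34&14&12\\
\pi^{1,j}&1&12&31&34&53&56\\
\text{discarded}&&&2&1&4&3
\end{array}$$

\begin{lemma}\label{lem:rows}
For $a\le i\le j$, the sequence $\row(w_i\cdots w_j)$ consists of the entries of $\row(w_a\cdots w_j)$ whose labels in $\pi^{a,j}$ are at least $i$.
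\end{lemma}

\begin{proof}
We use induction on $j$. The claim holds for $i=j$, since $w_j$ has label $j$ and all other labels are smaller. Let $i<j$, and write $\row(w_a\cdots w_{j-1})=x_1\cdots x_k$. If $w_j$ is appended to this row, it is also appended to $\row(w_i\cdots w_{j-1})$, and we are done.

Otherwise, by induction, inserting $w_j$ into $\row(w_i\cdots w_{j-1})$ removes the first of $x_p,\ldots,x_k$ whose label is at least $i$, if there is one. Setting $r_0=a-1$, we see that this entry is $x_{q_t}$ when $r_{t-1}<i\le r_t$, and that nothing is removed when $i>r_m$. Hence $x_{q_1}$ survives for no $i$, and for $t\ge2$ the entry $x_{q_t}$ survives exactly when $i\le r_{t-1}$. This agrees with the new labels.
\end{proof}

By Fact~\ref{fact:schensted} and Lemma~\ref{lem:rows}, $L(i,j)$ is the number of labels in $\pi^{a,j}$ that are at least $i$. In particular, a label $s\in[a,j]$ occurs in $\pi^{a,j}$ if and only if $L(s,j)>L(s+1,j)$. So the time at which $s$ is discarded does not depend on the choice of $a\le s$.

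\begin{definition}
The pair $(s,e)$ is an \emph{arc} of $w$, with \emph{left end} $s$ and \emph{right end} $e$, if $s$ is discarded at time $e$.
\end{definition}

No two arcs share a left end or share a right end, and
\begin{equation}\label{eq:arcs}
L(i,j)=(j-i+1)-|\{\text{arcs }(s,e): i\le s<e\le j\}|.
\end{equation}
It follows that a pair $s<e$ is an arc if and only if
$$L(s,e-1)+L(s+1,e)-L(s,e)-L(s+1,e-1)=1.$$
Thus the table and the set of arcs determine each other. Reversing both $w$ and the order of the alphabet reflects the table, and hence reflects the arcs. Every general statement about arcs therefore has a \emph{mirror image}, with left and right interchanged.

\subsection{The depth inequality}

\begin{definition}
An arc \emph{leaves} an interval $W$ if its left end is in $W$ and its right end is to the right of $W$. Let $\cA$ be a set of arcs that leave $W$. The \emph{depth} of $(s,e)$ in $\cA$ is the largest $d$ for which $\cA$ contains arcs $(s_1,e_1),\ldots,(s_d,e_d)=(s,e)$ with
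$$s_1<\cdots<s_d\qquad\text{and}\qquad e_1<\cdots<e_d.$$
\end{definition}

In our example the arcs that leave $W=[1,3]$ are $(1,4)$ and $(3,6)$. Their depths are 1 and 2, so equality can hold in the next theorem.

\begin{thm}\label{thm:depth}
If $\cA$ is a set of arcs that leave $W$, then the sum of the depths in $\cA$ is at most $|W|$.
\end{thm}

\begin{proof}
Let $W=[a,z]$. We begin with an observation about one step of Definition~\ref{def:labels}. When $r_t$ moves, it passes only labels smaller than itself, and the labels $r_t$ keep their relative order. Consequently:
\begin{itemize}
\item[($*$)] if $s<s'$ and $s$ is to the left of $s'$, then this remains so for as long as both labels are present.
\end{itemize}

For a label $s$ in $\pi$, let $\delta(s)$ be the greatest length of a decreasing subsequence of $\pi$ that begins with $s$. Let $\Phi(\pi)$ be the sum of all the $\delta(s)$. We claim that each step increases $\Phi$ by at most 1. Write $\delta$ and $\delta'$ for the values before and after the step that introduces the label $j$. By ($*$), and because $j$ is the largest label,
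\begin{equation}\label{eq:d1}
\delta'(s)\le\delta(s)\quad\text{for every old label $s$ that is not discarded.}
\end{equation}
If $j$ is appended, then $\delta'(j)=1$ and the claim follows.

Otherwise, consider a decreasing subsequence of the new sequence that begins with $r_t$, where $t<m$. Its remaining terms lie to the right of position $q_{t+1}$ and are smaller than $r_t$. So none of them has moved, and before the step they formed a decreasing subsequence following $r_{t+1}$. Hence
\begin{equation}\label{eq:d2}
\delta'(r_t)\le\delta(r_{t+1})\qquad(t<m).
\end{equation}
Next, every label $s$ that now follows $j$ used to occupy a position at least $p$. It was therefore either one of the $r_t$, or smaller than and to the right of one of them. In both cases $\delta'(s)\le\delta(s)\le\delta(r_t)$. So there is a $t$ with $\delta'(j)\le1+\delta(r_t)$. Applying \eqref{eq:d1} to $r_u$ for $u<t$ and \eqref{eq:d2} for $u\ge t$ gives
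$$\delta'(j)+\sum_{u<m}\delta'(r_u)\le1+\sum_{u\le m}\delta(r_u).$$
Together with \eqref{eq:d1} for the other labels, this proves the claim. We conclude that $\Phi(\pi^{a,z})\le|W|$.

Now let $(s,e)$ and $(s',e')$ be arcs of $\cA$ with $s<s'$ and $e<e'$. Both $s$ and $s'$ occur in $\pi^{a,z}$. If $s$ were to the left of $s'$ there, then by ($*$) the same would hold in $\pi^{a,e-1}$. This is impossible, since a label that is discarded is larger than every label to its right. So $s'$ is to the left of $s$. It follows that the depth of each arc $(s,e)\in\cA$ is at most the value of $\delta(s)$ in $\pi^{a,z}$, and the theorem follows.
\end{proof}

\section{Counting tables}\label{sec:count}

In this section we merge positions into blocks and bound the number of pairs of blocks that are joined by arcs. We say that an arc \emph{joins} $I$ to $J$ if its left end is in $I$ and its right end is in $J$.

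\begin{lemma}\label{lem:pairs}
Let $I_1,\ldots,I_p$ be disjoint subintervals of $W$, and let $J_1,\ldots,J_q$ be disjoint intervals to the right of $W$. The number $M$ of pairs $(I_x,J_y)$ that are joined by an arc satisfies
$$M\le\sqrt{2|W|(p+q)}.$$
\end{lemma}

\begin{proof}
Number the intervals from left to right, and let $\cA$ consist of one arc for each of the $M$ pairs. Arcs of equal depth in $\cA$ are nested. If we list them by increasing left end, then $x$ weakly increases, $y$ weakly decreases, and at each step one of them changes. So at most $p+q$ arcs have any given depth, and the $t$th smallest depth is at least $t/(p+q)$. By Theorem~\ref{thm:depth}, $|W|\ge M^2/(2(p+q))$.
\end{proof}

\begin{definition}
Let $b\le n$ be powers of 2. The \emph{$b$-blocks} are the intervals $[1,b]$, $[b+1,2b]$, \ldots, $[n-b+1,n]$. A \emph{$b$-cell} is an ordered pair $(I,J)$ of $b$-blocks, and it is \emph{occupied} if an arc joins $I$ to $J$. We write $E(b)$ for the number of occupied $b$-cells.
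\end{definition}

Let $W$ and $W'$ be the left and right halves of a $2\ell$-block, where $\ell\ge b$. Lemma~\ref{lem:pairs}, with $p=q=\ell/b$, shows that
\begin{equation}\label{eq:across}
\text{at most $2\ell/\sqrt b$ occupied $b$-cells $(I,J)$ have $I\subseteq W$ and $J\subseteq W'$.}
\end{equation}
Summing over all $\ell$ would lose a factor $\log n$. The point of the next theorem is to avoid that loss.

\begin{thm}\label{thm:sparse}
For all powers of two $b\le n$ we have $E(b)\le32\,n\,b^{-1/4}$.
\end{thm}

\begin{proof}
We use downward induction on $b$. Let $B=\min(n,(32b)^4)$. There are three kinds of occupied $b$-cells $(I,J)$.

\medskip\noindent
\textbf{Case 1:} $I=J$. There are at most $n/b$ such cells.

\medskip\noindent
\textbf{Case 2:} $I\ne J$, and both lie in the same $B$-block. Then $I$ and $J$ lie in the two halves of a $2\ell$-block, for a power of two $\ell$ with $b\le\ell<B$. By \eqref{eq:across}, each $\ell$ accounts for at most $n/\sqrt b$ cells, and there are at most $20+3\log b$ values of $\ell$.

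\medskip\noindent
\textbf{Case 3:} $I$ and $J$ lie in different $B$-blocks. Then $B<n$, so $B=(32b)^4$, and by induction $E(B)\le n/b$. We pass from $B$ to $b$ one side at a time.

For a $B$-block $W$, let $q_W$ be the number of later $B$-blocks to which $W$ is joined. Let $M_1$ be the number of joined pairs $(I,W')$, where $I$ is a $b$-block and $W'$ is a $B$-block to its right. Since $\sum q_W\le n/b$, Lemma~\ref{lem:pairs} and the Cauchy--Schwarz inequality give
$$M_1\le\sum_W\sqrt{2B(B/b+q_W)}\le\sqrt{2n(n/b+n/b)}=2n/\sqrt b.$$
Now apply the mirror image of Lemma~\ref{lem:pairs} to each $B$-block $W'$, divided into $b$-blocks, and to the earlier $b$-blocks that are joined to $W'$. In the same way, we find that the number of cells in this case is at most
$$\sqrt{2n(n/b+M_1)}\le\sqrt6\,n\,b^{-1/4}.$$

Since $\log b\le\frac52b^{1/4}$ for all $b\ge1$, the three cases together give
$$E(b)\le\left(1+20+\tfrac{15}2+\sqrt6\right)n\,b^{-1/4}\le32\,n\,b^{-1/4}.\qedhere$$
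\end{proof}

We can now count tables by the argument of Klazar~\cite{Klazar2000}.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The entries $L(i,i+1)$ determine the set of ascents of $w$, and all $2^{n-1}$ sets occur. This gives the lower bound.

Let $n$ be a power of 2. For $b=n,n/2,\ldots,2$ in turn, list the occupied $b$-cells lexicographically, and write four bits for each to say which of its four $b/2$-cells are occupied. The resulting string determines the occupied 1-cells, which are the arcs. By Theorem~\ref{thm:sparse} and the trivial bound $E(b)\le n$, its length is at most
$$4n\sum_{k\ge1}\min(1,32\cdot2^{-k/4})=4n\left(20+\frac1{2^{1/4}-1}\right)<104n.$$
So $T_n\le2^{104n}$ when $n$ is a power of 2. The table of a concatenation $uv$ contains the tables of $u$ and $v$, so $T_{m+n}\ge T_mT_n$. By Fekete's lemma, $T_n^{1/n}$ converges to its supremum, which is therefore at most $2^{104}$.
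\end{proof}

\section{Counting points of small depth}\label{sec:points}

The goal of this section is a structure that counts the points of a permutation in a quadrant, using space governed by their depths. Here we measure space in words and allow factors of $\log n$. They will disappear in Section~\ref{sec:main}, where we apply the structure to cells rather than to arcs.

\subsection{Locating a point among curves}

A \emph{curve} is a function $\varphi:\mathbb Z\to\mathbb Z$ with $|\varphi(u+1)-\varphi(u)|\le1$ for all $u$. We shall need the following result on hashing.

\begin{fact}[\cite{FKS1984}]\label{fact:fks}
A set of $N$ keys of $O(1)$ words each, with one word attached to each key, can be stored in $O(N)$ words so that membership can be tested and the attached word found in worst-case constant time.
\end{fact}

The proof of the next lemma adapts the parallel hashing of Beame and Fich~\cite{BeameFich2002}, and combines it with a recursion of the kind used by Yao~\cite{Yao1982} for range sums.

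\begin{lemma}\label{lem:curves}
Let $1\le m\le2n$ and $d\le n$, and let $\varphi_1,\ldots,\varphi_d$ be curves. There is a structure of $O(m(d+\log n)^7)$ words that, given integers $0\le u,v\le m$, returns $|\{c:\varphi_c(u)\le v\}|$ in time $O(\alpha(n))$.
\end{lemma}

\begin{proof}
Let $M$ be the least power of 2 larger than $m$, and let $D$ be the least power of 2 that is at least $\max(2d,4+\log n)$. Put $b_t=\min(M,D^{2^t})$, and let $k$ be least with $b_k=M$. Then $k\le D$. For $0\le t\le k$, divide $[0,M)^2$ into squares of side $b_t$, which we call the squares of \emph{level} $t$. They form $M/b_t$ columns.

\emph{Mark} each square that contains a point $(u,\varphi_c(u))$, and also mark the single square of level $k$. A curve meets at most two squares in a column, so each column contains at most $D$ marked squares. A square that contains a marked square is marked. The required answer is constant on an unmarked square, since within its column each curve stays above it or stays below it.

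For each marked square of level 0, tabulate the answers at all its points. For each marked square of level $t\ge1$, tabulate the answers on its unmarked subsquares of level $t-1$, of which there are at most $(b_t/b_{t-1})^2\le b_t$. These tables take $O(MD^2+kMD)$ words. By Fact~\ref{fact:fks} we can test in constant time whether a square is marked, and find its table. So it remains to find the least level $\tau$ at which the square containing $(u,v)$ is marked.

\medskip\noindent
\textbf{Testing several levels at once.} Fix levels $s<t_1<\cdots<t_g\le k$ with $g\le s+1$. We claim that $O(MD^5)$ words suffice to find the least $i$ with $\tau\le t_i$ in constant time, for queries with $\tau\le t_g$. Call this index $i^*$.

A column $U$ of level $s$ lies in one column of each level $t_i$. Let $K_i$ be the set of marked squares in that column, each identified by its index $\lfloor v/b_{t_i}\rfloor$. Call a function $f:[0,M)\to[0,D^3)$ \emph{good for $U$} if it is injective on each $K_i$. A random function fails with probability at most $gD^2/(2D^3)\le1/2$. So there is a list of $1+\log M$ functions that contains a good one for every $U$. We store the number of a good function for each $U$. For each $f$ in the list and each $v$ we store the \emph{sketch}
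$$\big(f(\lfloor v/b_{t_1}\rfloor),\ldots,f(\lfloor v/b_{t_g}\rfloor)\big)$$
as one integer less than $D^{3g}$.

Given $U$ and a sketch under its good function, let $\kappa_i$ be the square of $K_i$, if any, that $f$ sends to the $i$th coordinate of the sketch. Let $i_0$ be least such that $\kappa_{i_0},\ldots,\kappa_g$ all exist and are nested. We store $i_0$ and the height $v_0$ of some point of $\kappa_{i_0}$. As $s<k$, we have $b_s=D^{2^s}$, so the number of entries is at most
$$(M/b_s)D^{3g}\le MD^{3s+3-2^s}\le MD^5.$$

For $i\ge i^*$, the square $\kappa_i$ is the square of level $t_i$ containing $(u,v)$. Hence $i_0\le i^*$. For $i_0\le i<i^*$, the square $\kappa_i$ is marked and so does not contain $(u,v)$. Thus $i^*$ is the least $i\ge i_0$ with $\lfloor v/b_{t_i}\rfloor=\lfloor v_0/b_{t_i}\rfloor$. This equality depends only on the bitwise exclusive or of $v$ and $v_0$, so one more table of size $M$ gives $i^*$. This proves the claim.

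\medskip\noindent
\textbf{Choosing the tests.} Suppose we know that $s<\tau\le t$, where $t\le\min(k,A_c(s))$. We show by induction on $c$ that $c$ such tests determine $\tau$. If $c=0$, then $\tau=s+1$. Otherwise put $t_0=s$ and $t_i=\min(t,A_{c-1}(t_{i-1}))$, stopping when $t_g=t$. By the definition of $A_c$ we have $g\le s+1$. One test finds $i$ with $t_{i-1}<\tau\le t_i\le A_{c-1}(t_{i-1})$, and the induction applies.

We check directly whether $\tau\le1$, and if not we start with $s=1$, $t=k$ and $c=\alpha(n)$. The intervals $(s,t]$ that can arise after a given number of tests are disjoint. So we need to prepare at most $k\alpha(n)=O(D^2)$ tests, and the total space is $O(MD^7)$.
\end{proof}

\subsection{Ranked point sets}

\begin{definition}
A \emph{ranked point set} of size $m$ is a subset $P$ of $[1,m]^2$ with one point in each row and column, together with a positive integer \emph{rank} $\lambda(p)$ for each point, such that
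$$\lambda(x,y)>\lambda(x',y')\quad\text{whenever $x<x'$ and $y>y'$.}$$
\end{definition}

Every subset of a ranked point set is again one, after its rows and columns are renumbered.

\begin{lemma}\label{lem:ranked}
Let $P$ be a ranked point set of size $m\le n$, with ranks at most $n$ and with nonnegative integer weights whose sum is at most $n$. There is a structure of
$$O\Big(1+m\log^7n+\sum_{p\in P}\sqrt{\lambda(p)}\Big)$$
words that, given $0\le X,Y\le m$, returns the total weight of the points with $x\le X$ and $y\le Y$ in time $O(\alpha(n))$.
\end{lemma}

\begin{proof}
Call a point \emph{northwest} if $x\le X$ and $y>Y$, and \emph{southeast} if $x>X$ and $y\le Y$. Every northwest point has larger rank than every southeast point. If all ranks are equal, then one of these two kinds is absent. The answer is then the smaller of the weight of $\{x\le X\}$ and the weight of $\{y\le Y\}$, and both can be tabulated in $O(m)$ words. We reduce the general case to this one in a bounded number of stages.

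In one stage, each point is given a \emph{digit} in $\{0,\ldots,d-1\}$ that is a weakly increasing function of its rank. Let $r$ be the largest digit of a southeast point, or 0 if there is none. No point with digit larger than $r$ is southeast, and no point with digit smaller than $r$ is northwest. So the answer is the total weight of the three sets
$$\{\text{digit}>r,\ y\le Y\},\qquad\{\text{digit}<r,\ x\le X\},\qquad\{\text{digit}=r,\ x\le X,\ y\le Y\}.$$
Tables of size $O(md)$ give the first two weights. They also give the values of $X$ and $Y$ for the renumbered set of points with digit $r$, which is passed to the next stage if it is nonempty.

To find $r$, put $u=X+Y$ and $v=Y-X+m$. A point $(x,y)$ is southeast if and only if $v\ge m+\max(u-2x+2,\,2y-u)$. For each $c$ from 1 to the largest digit that occurs, let
$$\varphi_c(u)=m+\min\max(u-2x+2,\,2y-u),$$
where the minimum is over the points with digit at least $c$. Then $\varphi_c$ is a curve, and $r=|\{c:\varphi_c(u)\le v\}|$. By Lemma~\ref{lem:curves}, the stage takes time $O(\alpha(n))$ and uses $O((d+\log n)^7)$ words per point.

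In the first stage the digit is $\lfloor\log\lambda\rfloor$, so $d\le1+\log n$. This leaves a set whose ranks lie in $[\rho,2\rho)$ for a power of two $\rho$. If $\rho>1$, write $\lambda-\rho$ with 14 digits in base $d=\lceil\rho^{1/14}\rceil$, and use these digits in 14 more stages, the most significant first. After that all ranks are equal. Each point belongs to one set at each stage, and in the later stages $d^7=O(\sqrt\lambda)$. The space bound follows.
\end{proof}

\begin{remark}\label{rmk:patterns}
Every permutation occurs as a pattern among the arcs of some word. To see this, rank its points with values in $[1,d]$. As in the proof above, the number $C(X,Y)$ of points with $x\le X$ and $y\le Y$ is the minimum over $0\le r\le d$ of $|\{\lambda>r,\,y\le Y\}|+|\{\lambda\le r,\,x\le X\}|$.

Take $d+1$ disjoint bands of values, with band 0 highest, and use the values in each band in increasing order. For $x=m,\ldots,1$, write a decreasing run with one letter from each of the bands $0,\ldots,\lambda-1$, where $\lambda$ is the rank of the point in column $x$. Then, for $y=1,\ldots,m$, write a decreasing run through the bands $\lambda,\ldots,d$, where $\lambda$ is the rank of the point in row $y$.

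Consider the factor formed by the last $X$ runs of the first part and the first $Y$ runs of the second. Suppose that an increasing subsequence of it leaves the first part in band $r$, taking $r=d$ if it misses that part. It uses at most one letter from each run, and only runs that meet band $r$. So it is no longer than band $r$ itself, and the factor has
$$\lis=\max_r\big(|\{\lambda>r,\,x\le X\}|+|\{\lambda\le r,\,y\le Y\}|\big)=X+Y-C(X,Y).$$
By \eqref{eq:arcs}, an arc joins run $x$ to run $y$ exactly when $(x,y)$ is a point.
\end{remark}

\section{The range LIS problem}\label{sec:main}

We now prove Theorem~\ref{thm:main}. By adding letters at both ends of $w$, we may assume that $n$ is a power of 2, that it exceeds any given constant, and that queries avoid the first and last positions. By \eqref{eq:arcs}, it is then enough to count the arcs that have both ends strictly between two given positions $i<j$. We first treat intervals made of whole blocks.

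\begin{lemma}\label{lem:blocks}
Let $b$ be a power of 2 with $\log^{20}n\le b\le n$. Give the occupied $b$-cells nonnegative integer weights whose sum is at most $n$. There is a structure of $O(n/\log n)$ bits that, given $b$-blocks $I$ and $J$, returns in time $O(\alpha(n))$ the total weight of the cells $(I',J')$ with $I\le I'$ and $J'\le J$.
\end{lemma}

\begin{proof}
If $I>J$ the answer is 0, and we store the answers for $I=J$. If $I<J$, then $I$ and $J$ lie in the halves $W$ and $W'$ of a unique $2\ell$-block. The number $\ell$ is found from the exclusive or of their indices, counted from 0, by a table of size $n/b$. The contribution of the cells lying within $W$ depends only on $I$ and $\ell$, and that of the cells within $W'$ depends only on $J$ and $\ell$. We store all of these in $O((n/b)\log n)$ words.

For the remaining cells, let $\cA$ contain one arc from each occupied $b$-cell with $I'\subseteq W$ and $J'\subseteq W'$, and give it the weight of its cell. Number these arcs by $x$ in decreasing order of left end, and by $y$ in increasing order of right end. With depth in $\cA$ as rank, they form a ranked point set. The cells to be counted are those with $x\le X$ and $y\le Y$, where $X$ depends only on $I$ and $\ell$, and $Y$ only on $J$ and $\ell$. We store these numbers too, and apply Lemma~\ref{lem:ranked}.

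By \eqref{eq:across} the point set has size $m\le2\ell/\sqrt b$, and by Theorem~\ref{thm:depth} its ranks have sum at most $\ell$. Hence
$$\sum_p\sqrt{\lambda(p)}\le\sqrt{m\ell}\le\sqrt2\,\ell\,b^{-1/4}.$$
The structure for this block therefore has $O(\ell/\log^3n)$ words. For each $\ell$ there are $n/(2\ell)$ blocks, so the total is $O(n/\log^2n)$ words.
\end{proof}

To account for the two partial blocks at the ends of the interval, we use a sequence of smaller block sizes, as in~\cite{PSZ2022,KozmaOpler2025}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $k_0=0$ and $k_t=k_{t-1}+1+\lfloor k_{t-1}/16\rfloor$, and let $b_t=2^{k_t}$. Then
$$g_t:=b_t/b_{t-1}\le2b_t^{1/16}.$$
Let $h$ be least with $b_h\ge\log^{20}n$, so that $b_h\le2\log^{22}n\le n$.

Let $I_t$ and $J_t$ be the $b_t$-blocks containing $i$ and $j$. Let $N_t$ be the number of arcs whose left end is to the right of $I_t$ and whose right end is to the left of $J_t$. We want $N_0$. For $t\ge1$ we have
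$$N_{t-1}=N_t+V_t+V'_t,$$
where
\begin{itemize}
\item $V_t$ counts the arcs with left end in $I_t$ to the right of $I_{t-1}$, and right end to the left of $J_{t-1}$;
\item $V'_t$ counts the arcs with left end to the right of $I_t$, and right end in $J_t$ to the left of $J_{t-1}$.
\end{itemize}
Lemma~\ref{lem:blocks} gives $N_h$, if each cell is weighted by its number of arcs. We next show how to compute $V_1+\cdots+V_h$.

\medskip\noindent
\textbf{The tables.} Suppose that $a$ occupied cells $(I_t,J)$ have $J<J_t$. Put $\sigma_t=2a+1$ if $(I_t,J_t)$ is occupied, and $\sigma_t=2a$ otherwise. A second copy of the structure in Lemma~\ref{lem:blocks}, with all weights equal to 1, gives $\sigma_h$ by taking differences of a constant number of queries.

For a fixed block $I_t$, we claim that $V_t$ and $\sigma_{t-1}$ are determined by $\sigma_t$, the position of $I_{t-1}$ within $I_t$, and the position of $J_{t-1}$ within $J_t$. If $\sigma_t$ is odd, then it determines $J_t$, and the claim is clear. If $\sigma_t=2a$, then no arc joins $I_t$ to $J_t$. In that case the arcs starting in $I_t$ that end to the left of $J_{t-1}$ are exactly those in the first $a$ occupied cells of $I_t$. Moreover, $(I_{t-1},J_{t-1})$ is not occupied. This again determines $V_t$ and $\sigma_{t-1}$.

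For each $1\le t\le h$ and each $b_t$-block we tabulate these two numbers. If the block is the first coordinate of $m$ occupied cells, its table has $(2m+1)g_t^2$ entries. Each entry needs $O(k_t)$ bits, because at most $b_t$ arcs start in the block. By Theorem~\ref{thm:sparse}, the tables for a given $t$ have total size
$$O\big((E(b_t)+n/b_t)\,g_t^2\,k_t\big)=O\big(n\,k_t\,2^{-k_t/8}\big)$$
bits. As the $k_t$ are distinct, the sum over $t$ is $O(n)$.

\medskip\noindent
\textbf{The layout.} The \emph{record} of a $b_t$-block consists of $g_t$ offsets, followed by its table, followed by the records of the $b_{t-1}$-blocks inside it. The offsets give the starting points of these smaller records relative to the start of this one. The record of a 1-block is empty.

For each $s\le t$, the tables of the $b_s$-blocks inside a $b_t$-block have at most $3b_tg_s^2$ entries in all. So the record has $O(b_t^2)$ bits, and a fixed width of $O(k_t)$ bits suffices for its offsets. The offsets then add only a constant factor to the space used by the tables. We keep a one-word pointer to the record of each $b_h$-block. From the record of $I_t$ and the value $\sigma_t$ we now obtain $V_t$, $\sigma_{t-1}$ and the record of $I_{t-1}$ in constant time.

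\medskip\noindent
\textbf{The last levels.} Let $h'$ be largest with $b_{h'}\le\log^{1/4}n$. Since $k_t\ge\frac{17}{16}k_{t-1}$, the difference $h-h'$ is bounded. So we obtain $V_h,\ldots,V_{h'+1}$ and $\sigma_{h'}$ in constant time. The sum $V_1+\cdots+V_{h'}$ is computed by a fixed procedure from the record of $I_{h'}$, the value $\sigma_{h'}$, and the positions of $i$ and $j$ within $I_{h'}$ and $J_{h'}$. These data occupy $O(\sqrt{\log n})$ bits. We tabulate the result for all bit strings of that length, in $o(n)$ bits, and find the sum with one lookup.

\medskip
The sum $V'_1+\cdots+V'_h$ is computed in the same way from records attached to the blocks $J_t$. Here $\sigma_t$ is replaced by $\sigma'_t$, which is defined by counting the occupied cells $(I,J_t)$ with $I>I_t$. The numbers $\sigma'_t$ and the positions of $I_{t-1}$ and $J_{t-1}$ determine $V'_t$ and $\sigma'_{t-1}$ by the argument above. Altogether we use $O(n)$ bits, and a query makes a constant number of calls to Lemma~\ref{lem:blocks} and a constant number of other operations.
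\end{proof}

\begin{remark}
By reversing the order of the alphabet, or by breaking ties the other way, we see that both theorems also hold for decreasing and for weakly monotone subsequences.

Theorem~\ref{thm:main} also applies to longest common subsequences. Let $x$ and $y$ be strings, with $|y|=n$, that have $r$ pairs of positions carrying equal letters. Following Hunt and Szymanski~\cite{Hunt1977}, replace each letter of $y$ by the decreasing list of its positions in $x$. The common subsequences of $x$ and $y_i\cdots y_j$ correspond to the strictly increasing subsequences of a factor of the resulting word, which has length $r$. The ends of that factor can be found in constant time from a unary encoding of the lengths of the lists, equipped with a select structure~\cite{Clark1996}. So the lengths of the longest common subsequences of $x$ with all factors of $y$ can be stored in $O(n+r)$ bits, with query time $O(\alpha(n+r))$.
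\end{remark}

\begin{thebibliography}{99}

\bibitem{Albert2004} M.~H. Albert, A.~Golynski, A.~M. Hamel, A.~L\'opez-Ortiz, S.~S. Rao and M.~A. Safari. Longest increasing subsequences in sliding windows. \emph{Theoret. Comput. Sci.} 321 (2004), 405--414.

\bibitem{BeameFich2002} P.~Beame and F.~E. Fich. Optimal bounds for the predecessor problem and related problems. \emph{J. Comput. System Sci.} 65 (2002), 38--72.

\bibitem{Clark1996} D.~Clark. \emph{Compact Pat trees}. Ph.D. thesis, University of Waterloo, 1996.

\bibitem{Gravina2026} F.~di Gravina and F.~D. Di Gregorio. Deterministic algorithms for range LIS and its relatives. arXiv:2611.40031.

\bibitem{FischerHeun2011} J.~Fischer and V.~Heun. Space-efficient preprocessing schemes for range minimum queries on static arrays. \emph{SIAM J. Comput.} 40 (2011), 465--492.

\bibitem{FKS1984} M.~L. Fredman, J.~Koml\'os and E.~Szemer\'edi. Storing a sparse table with $O(1)$ worst case access time. \emph{J. ACM} 31 (1984), 538--544.

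\bibitem{GGK2024} P.~Gawrychowski, E.~Gorbachev and T.~Kociumaka. Core-sparse Monge matrix multiplication: improved algorithm and applications. arXiv:2408.04613.

\bibitem{Hunt1977} J.~W. Hunt and T.~G. Szymanski. A fast algorithm for computing longest common subsequences. \emph{Comm. ACM} 20 (1977), 350--353.

\bibitem{JaJa2004} J.~J\'aJ\'a, C.~W. Mortensen and Q.~Shi. Space-efficient and fast algorithms for multidimensional dominance reporting and counting. In \emph{Proc. ISAAC 2004}, 558--568.

\bibitem{Karthik2024} Karthik C.~S. and S.~Rahul. Range longest increasing subsequence and its relatives. arXiv:2404.04795.

\bibitem{Klazar2000} M.~Klazar. The F\"uredi--Hajnal conjecture implies the Stanley--Wilf conjecture. In \emph{Formal Power Series and Algebraic Combinatorics}, Springer, 2000, 250--255.

\bibitem{Korogi2026} K.~Korogi. Near-linear preprocessing for range weighted longest increasing subsequence queries. arXiv:2610.20983.

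\bibitem{KozmaOpler2025} L.~Kozma and M.~Opler. Compact representations of pattern-avoiding permutations. arXiv:2510.20382.

\bibitem{MarcusTardos2004} A.~Marcus and G.~Tardos. Excluded permutation matrices and the Stanley--Wilf conjecture. \emph{J. Combin. Theory Ser. A} 107 (2004), 153--160.

\bibitem{Patrascu2007} M.~P\u{a}tra\c{s}cu. Lower bounds for 2-dimensional range counting. In \emph{Proc. STOC 2007}, 40--46.

\bibitem{PSZ2022} M.~Pilipczuk, M.~Soko{\l}owski and A.~Zych-Pawlewicz. Compact representation for matrices of bounded twin-width. In \emph{Proc. STACS 2022}.

\bibitem{Schensted1961} C.~Schensted. Longest increasing and decreasing subsequences. \emph{Canad. J. Math.} 13 (1961), 179--191.

\bibitem{Tiskin2008} A.~Tiskin. Semi-local string comparison: algorithmic techniques and applications. \emph{Math. Comput. Sci.} 1 (2008), 571--603. Extended version at arXiv:0707.3619.

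\bibitem{Tiskin2015} A.~Tiskin. Fast distance multiplication of unit-Monge matrices. \emph{Algorithmica} 71 (2015), 859--888.

\bibitem{Yao1982} A.~C. Yao. Space-time tradeoff for answering range queries. In \emph{Proc. STOC 1982}, 128--136.

\end{thebibliography}
\end{document}
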